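# The Hitchin metric at small radius and the moduli space of monopoles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Hitchin's metric in the limit $R\to0$, opposite to the regime in which the instanton expansion of Gaiotto, Moore and Neitzke applies. The moduli spaces we consider are the periodic Toda systems, which belong to pure $\mathcal N=2$ gauge theory. For every affine Dynkin diagram we prove that the metric, rescaled by $\log(1/R)$, has as a pointed limit the $L^2$ metric on a moduli space of solutions of Nahm's equations. For $SU(N)$ the limit is the moduli space of centred monopoles of charge $N$. For $SU(2)$ it is the Atiyah–Hitchin manifold, as Seiberg and Witten predicted in 1996. The comparison is quantitative and uniform on regions whose rescaled size tends to infinity. For $SU(2)$ the scale factor is $4\log(1/R)-4\gamma_E$ and the relative error on compact sets is $O(\log^{-2}R)$.

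## 1 Introduction

In [GMN10] and [GMN13] D. Gaiotto, G. Moore and A. Neitzke (GMN) proposed a description of the hyperkähler metric of a Hitchin system. It starts from the semiflat metric and adds corrections that are exponentially small in a parameter $R$, the radius of a circle on which a four-dimensional field theory is compactified. Much is now known for large $R$. Convergence to the semiflat metric was proved in [MSWW19], [DN19], [Fre20], [FMSW22] and [Moc23]. The twistorial construction itself was studied for weakly parabolic Higgs bundles by M. Holdt in [Hol21], which was the starting point of this article. All of these works treat the instanton corrections as a small perturbation.

The other end of the range is the subject of an older prediction. N. Seiberg and E. Witten argued in [SW96] that for pure $SU(2)$ gauge theory the metric degenerates, as $R\to0$, to the Atiyah–Hitchin metric. For $SU(N)$ the expected limit is the moduli space of $N$ centred monopoles [CH97]. The same expectation appears in the work of S. Cherkis and A. Kapustin on periodic monopoles [CK02]. In this limit the instanton corrections are no longer small. H.-Y. Chen, N. Dorey and K. Petunin recovered the one-instanton term of the Atiyah–Hitchin metric from the GMN equation in [CDP10], and pointed out the difficulty of taking the limit of the full equation.

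We know of no proof of this prediction, even for $SU(2)$. The closest results are the following. L. Foscolo constructed periodic monopoles from well separated Euclidean ones [Fos17]. S. Cao identified the moduli spaces of charge two periodic monopoles isometrically with wild Hitchin spaces [Cao26]. For tame Higgs bundles with small weights, degenerations of Hitchin's metric to quiver varieties were found by L. Fredrickson and A. Yae [FY26] and by L. Heller, S. Heller and C. Meneses [HHM25], [HHM26]. Here we prove the prediction for the $L^2$ metric and for all simple gauge algebras.

We now describe the steps. The Hitchin system of pure gauge theory is the periodic Toda system of an affine Dynkin diagram [MW96]. Its moduli space $\mathcal M_R$ consists of Higgs bundles on a cylinder with an irregular singularity at each end. Deleting a node of the diagram gives a semisimple group $G_0$. In section 2 we identify an open subset of $\mathcal M_R$, for all $R$ at once, with the universal centralizer $\mathcal J$ of $G_0$.

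For small $R$ the two irregular regions are separated by a neck of length about $2\ell$, where $\ell$ is a fixed multiple of $\log(1/R)$. In section 3 we construct a rotationally symmetric solution for each end. Seen from the neck, it looks like a principal Nahm pole at a definite position. The two positions determine an interval for each simple factor of $G_0$.

Nahm's equations on these intervals give a complete hyperkähler metric $g_N$ on $\mathcal J$. To a point of $\mathcal J$ we attach a number $\delta$, the sum of $1/\ell$ and the size of the spectral curve of its Nahm solution. In section 4 we estimate Nahm solutions and their variations near a pole in terms of $\delta$ alone. Section 5 then gives our first result.

**Theorem 1.1.** *There are $\delta_0,C>0$ with the following property. For every $R<1$ and every point of $\mathcal J\subset\mathcal M_R$ with $\delta\le\delta_0$, the Higgs bundle has a unique adapted harmonic metric. On the whole cylinder it lies within distance $C\delta^2$ of a metric glued from the Nahm solution and the two symmetric solutions.*

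In section 6 we compare the metrics on the moduli spaces. The norm of a tangent vector is an infimum, so Theorem 1.1 and a test form give an upper bound for Hitchin's metric $g_R$. The two holomorphic symplectic forms coincide, and this turns the upper bound into a lower bound.

**Theorem 1.2.** *At every point of $\mathcal J\subset\mathcal M_R$ with $\delta\le\delta_0$,*
$$(1-C\delta^2)\,g_N\le g_R\le(1+C\delta^2)\,g_N .$$

Let $g_1$ be the Nahm metric for intervals of length one. A dilation $\varsigma_R$ of $\mathcal J$ relates it to $g_N$, and we obtain the three-dimensional limit.

**Theorem 1.3.** *As $R\to0$, the metrics $2\ell\,\varsigma_R^*g_R$ converge to $g_1$ uniformly on compact subsets of $\mathcal J$. If $G_0$ is simple and $L=2\ell+\mathrm{const}$ is the length of the interval, then on compact subsets*
$$L\,\varsigma_R^*g_R=g_1+O(L^{-2}).$$
*For the diagram $A_{N-1}^{(1)}$ the limit is, up to scale, the moduli space of centred $SU(2)$ monopoles of charge $N$. For $N=2$, with quadratic differentials $(w+u+w^{-1})\,dw^2/w^2$, it is the Atiyah–Hitchin manifold and $L=4\log(1/R)-4\gamma_E$, where $\gamma_E$ is Euler's constant.*

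For a general gauge algebra one takes the dual of its untwisted affine diagram and deletes the affine node. Then $G_0$ has the Langlands dual Lie algebra and $2\ell=2h^\vee\log(1/R)$, with $h^\vee$ the dual Coxeter number. The limit is the three-dimensional Coulomb branch of [BFN18].

The proofs work directly with Hitchin's equation. They make no claim about the solvability of the GMN integral equation for small $R$, and theories with matter are not treated.

## 2 Toda Higgs bundles

In this section we introduce the moduli space, its chart $\mathcal J$ and the $L^2$ metric. Throughout the article $c$ and $C$ denote positive constants that depend only on the data fixed in subsection 2.1.

### 2.1 Loop algebras

Fix an affine Dynkin diagram, twisted or untwisted, with marks $a_i$. Fix a node $\nu$ and put $\theta=a_\nu/\sum_ia_i$. By [Kac90, §8.3–8.6] there are a simple Lie algebra $\mathfrak g$ and an automorphism $\sigma$ of finite order $m$, with eigenspaces $\mathfrak g_k$ for the eigenvalues $e^{2\pi ik/m}$, such that the following holds.

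* The loop algebra $L\mathfrak g=\bigoplus_{k\in\mathbb Z}w^k\mathfrak g_k$ is the derived affine algebra modulo its centre.
* The algebra $\mathfrak g_0$ is semisimple, with Cartan subalgebra $\mathfrak t$ and simple roots $\alpha_i$, $i\ne\nu$.
* The $\mathfrak g_0$-modules $\mathfrak g_{\pm1}$ are irreducible, and together with $\mathfrak g_0$ they generate $\mathfrak g$. The highest weight $-\alpha_\nu$ of $\mathfrak g_1$ satisfies $\sum_ia_i\alpha_i=0$.

For the affine node of an untwisted diagram one has $\sigma=1$ and $\mathfrak g_k=\mathfrak g$.

Let $G\subset GL(\mathfrak g)$ be the adjoint group. Let $G_0$ be the connected subgroup with Lie algebra $\mathfrak g_0$, and let $B_0\subset G_0$ be the Borel subgroup, with Lie algebra $\mathfrak b_0$. Choose a $\sigma$-invariant compact real form compatible with $\mathfrak t$, and write $Y^*$ for minus the conjugate of $Y$. With $\kappa$ the Killing form, $\langle X,Y\rangle=\kappa(X,Y^*)$ is a Hermitian product.

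Fix a principal $\mathfrak{sl}_2$-triple $(E,H,F)$ in $\mathfrak g_0$ with $E=F^*$ and $F=\sum_{i\ne\nu}F_i$, where $F_i$ has weight $-\alpha_i$. Fix highest weight vectors $P\in\mathfrak g_1$ and $P'\in\mathfrak g_{-1}$. We also write $F_\nu=P$.

For $Y\in\mathfrak g_k$ with $[H,Y]=2nY$ set
$$\deg(w^kY)=k/\theta-n .$$
The generators $F_i$ ($i\neq\nu$) and $wP$ have degree $1$, so this is the principal $\mathbb Z$-grading of $L\mathfrak g$. Terms with $k>0$ have degree $\ge1$, and terms with $k<0$ have degree $\le-1$.

Since $\mathfrak g_{-k}$ is dual to $\mathfrak g_k$, all of this also holds for $(\sigma^{-1},w^{-1},P')$, with the same $\theta$ and permuted marks. We therefore treat the end $w=\infty$ in detail and mark the corresponding objects at $w=0$ by a prime.

Let $S=F+\ker(\operatorname{ad}E|_{\mathfrak g_0})$ be the Kostant slice. The unipotent radical of $B_0$ acts freely on $F+\mathfrak b_0$ with cross-section $S$ [Kos78]. For $x\in S$ the components of $x-F$ have $H$-weights $2j$, where $j\ge1$ runs through the exponents of $\mathfrak g_0$. They are given by invariant polynomials in $x$ of degree $j+1$. The universal centralizer is
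$$\mathcal J=\{(x,p)\in S\times G_0:\ \operatorname{Ad}_px=x\}.$$

### 2.2 The moduli space

For $0<R<1$ put $\ell=\theta^{-1}\log(1/R)$. We use the coordinates
$$w=e^{t+iy},\qquad s=\ell-t,\qquad s'=\ell+t,\qquad z=e^{-\ell}w,\qquad z'=e^{-\ell}w^{-1},$$
so that $|z|=e^{-s}$ and $|z'|=e^{-s'}$.

**Definition 2.1.** A *Toda Higgs bundle* consists of a $\sigma$-twisted $\mathbb Z/m$-equivariant holomorphic $G$-bundle on $\mathbb{CP}^1$, reductions to $B_0$ at $0$ and $\infty$, and an equivariant Higgs field $\Phi\,dw/w$ on $\mathbb C^\times$. Near $\infty$ we require an equivariant trivialization, compatible with the reduction, in which $\Phi-(F+zP)$ is a convergent sum of terms of degree $\le0$. Near $0$ we require the same with $F+z'P'$. The space of isomorphism classes is $\mathcal M_R$.

In a trivialization, equivariance means $\Phi(e^{2\pi i/m}w)=\sigma\Phi(w)$. Multiplying $F+wP$ by $R$ and conjugating by $R^{H/2}$ gives $F+zP$. Hence Hitchin's equation on $\mathcal M_R$ is the $R$-rescaled equation $F_A+R^2[\varphi,\varphi^*]=0$ for Higgs fields whose singularities do not depend on $R$.

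To $(x,p)\in\mathcal J$ we associate the trivial bundle with the reductions $B_0$ at $\infty$ and $pB_0$ at $0$, and the Higgs field
$$\Phi=x+zP+z'\operatorname{Ad}_pP'. \tag{2.1}$$
For untwisted diagrams, charts of this kind appear in the work of X. Jin and Z. Yun [JY26].

**Lemma 2.2.** *This identifies $\mathcal J$ with an open subset of $\mathcal M_R$.*

*Proof.* An isomorphism from $(x,p)$ to $(\tilde x,\tilde p)$ is a constant $k\in B_0$ with $\operatorname{Ad}_kx=\tilde x$ and $\operatorname{Ad}_kP=P$. By Kostant's theorem $x=\tilde x$ and $k$ is central in $G_0$. Since $k$ fixes $P$, it acts trivially on $\mathfrak g_{\pm1}$, so $k=1$. Then $\tilde p^{-1}p\in B_0$ fixes $x$ and $P'$, and it is trivial for the same reason.

A small deformation of the trivial bundle is trivial. Its Higgs field contains only the powers $w^{-1},w^0,w$. Applying Kostant's theorem at both ends brings it into the form (2.1). ∎

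### 2.3 Harmonic metrics and the $L^2$ metric

A *metric* is an equivariant map $h$ from $\mathbb C^\times$ to the positive Hermitian elements of $G$. It defines $|Y|_h^2=\langle hY,Y\rangle$ and $Y^{*_h}=\operatorname{Ad}_{h^{-1}}Y^*$. With $\partial=\frac12(\partial_t-i\partial_y)$, Hitchin's equation is
$$\mathcal N(h):=[\Phi,\Phi^{*_h}]-\bar\partial(h^{-1}\partial h)=0 .$$
Its solutions are called harmonic. If $h_1^{-1}h_2=e^B$ with $B$ Hermitian for $h_1$, the distance $d(h_1,h_2)$ is the largest eigenvalue of $\operatorname{ad}B$.

We use two standard inequalities, see [Don84, §2] and [Sim88, Lemma 3.1]. Let $h_2$ be harmonic and $\Delta=\partial_t^2+\partial_y^2$. With the norms and the Chern connection $\nabla$ of $h_1$,
$$\Delta\, d(h_1,h_2)\ge-C|\mathcal N(h_1)|\quad\text{weakly}, \tag{2.2}$$
$$\Delta\operatorname{tr}e^B\ge c\big(|\nabla B|^2+|[\Phi,B]|^2\big)-C|B|\,|\mathcal N(h_1)|\quad\text{where }d\le1. \tag{2.3}$$

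Since $\sum a_i\alpha_i=0$, there is a real $U_*\in\mathfrak t$ for which the numbers $|F_i|^2e^{-\alpha_i(U_*)}$ are proportional to the $a_i$. Put
$$U_\infty(s)=\theta sH+U_*,\qquad h_\infty=e^{U_\infty}.$$
We have $[F_i^*,F_j]=\delta_{ij}|F_i|^2\alpha_i^\sharp$, where $\alpha_i^\sharp\in\mathfrak t$ is dual to $\alpha_i$. Hence $F+zP$ is normal with respect to $h_\infty$. A term of $L\mathfrak g$ of degree $n$, written in the variable $z$, has $h_\infty$-norm proportional to $e^{-n\theta s}$.

A metric for (2.1) is *adapted* if $d(h,h_\infty)$ is bounded near $\infty$ and $d(p^*hp,h'_\infty)$ is bounded near $0$.

**Lemma 2.3.** *There is at most one adapted harmonic metric.*

*Proof.* For two of them, $\operatorname{tr}e^B$ is bounded and subharmonic on $\mathbb C^\times$, hence constant. By Simpson's identity, from which (2.3) is derived, $B$ is holomorphic and commutes with $\Phi$. Being bounded at $\infty$, it contains only terms of degree $\le0$. Being bounded at $0$, it contains no negative powers of $w$. So $B\in\mathfrak b_0$ is constant and $[x,B]=0$. Its component of lowest $H$-weight then commutes with $F$, which forces $B=0$. ∎

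Write a tangent vector to $\mathcal J$ as $(\dot x,\gamma)$ with $\gamma=\dot pp^{-1}$. Then
$$\dot x+[x,\gamma]=\operatorname{Ad}_p\dot x,\qquad \dot\Phi=\dot x+z'[\gamma,\operatorname{Ad}_pP'].$$
Its Dolbeault representatives are the forms with $(0,1)$- and $(1,0)$-components
$$v_\eta=(\bar\partial\eta,\ \dot\Phi+[\Phi,\eta]), \tag{2.4}$$
where $\eta$ is smooth and equivariant, equal to $0$ near $w=\infty$ and to $\gamma$ near $w=0$. In the frames at the two ends they contain only terms of degree $\le-1$, so they are square integrable.

The $L^2$ metric is the squared norm of the harmonic representative, which is the projection of $v_\eta$ orthogonal to the infinitesimal complex gauge transformations. Equivalently,
$$g_R(\dot x,\gamma)=\inf_\eta\|v_\eta\|_h^2,\qquad\|v\|_h^2=\frac1{2\pi}\int|v|_h^2\,dt\,dy, \tag{2.5}$$
where $h$ is the adapted harmonic metric. The general theory of such metrics is due to O. Biquard and P. Boalch [BB04]. We construct $h$ directly where we need it.

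## 3 The symmetric solution at an end

In this section we solve Hitchin's equation for $\Phi_+=F+zP$. For $h=e^{U(s)}$ with real $U\in\mathfrak t$ it becomes the radial affine Toda equation
$$U''=-4\sum_ik_i(s)e^{-\alpha_i(U)}\alpha_i^\sharp,\qquad k_i=|F_i|^2\ \ (i\ne\nu),\quad k_\nu=|P|^2e^{-2s}. \tag{3.1}$$
Without the term $i=\nu$ it is solved by $\log(2s)H$, the principal Nahm pole. In type $A$ the solution we need is the $tt^*$ solution of projective space [CV92], [GIL15]. We give a short construction for all types.

Let $\mathfrak g_0=\bigoplus_\lambda\mathfrak g^\lambda$ be the decomposition into simple ideals, with $H=\sum_\lambda H_\lambda$. Let
$$\mathcal C=\operatorname{ad}F\operatorname{ad}E+\tfrac12\operatorname{ad}H+\tfrac14(\operatorname{ad}H)^2$$
be the Casimir operator on $\mathfrak g_0$. Its eigenvalues are $j(j+1)$, where $j$ runs through the exponents.

**Proposition 3.1.** *There are a solution $U$ of (3.1) on $\mathbb R$ and real constants $c_\lambda$ with the following properties.*

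1. *As $s\to-\infty$, the difference $U-U_\infty$ decays faster than every exponential.*
2. *As $s\to+\infty$, the function $V=U-\sum_\lambda\log\big(2(s+c_\lambda)\big)H_\lambda$ satisfies $|V|+s|V'|+s^2|V''|\le Cs^{-2}$.*

*No other solution is at bounded distance from $U$.*

*Proof.* Let $U_0$ be smooth, equal to $U_\infty$ for $s\le-1$ and to $\log(2s)H$ for $s\ge1$. Put $\omega_i=4k_ie^{-\alpha_i(U_0)}$. The equation for $X=U-U_0$ is
$$X''=\sum_i\omega_i\big(1-e^{-\alpha_i(X)}\big)\alpha_i^\sharp+f,$$
where $f$ vanishes for $s\le-1$ and is $O(e^{-s})$. It is the Euler–Lagrange equation of
$$\int_{\mathbb R}\Big(\tfrac12|X'|^2+\sum_i\omega_i\big(e^{-\alpha_i(X)}-1+\alpha_i(X)\big)+\langle f,X\rangle\Big)ds .$$

The sum is nonnegative. On $[0,1]$ it is at least $c|X|^2-C$, because $\sum a_i\alpha_i=0$. The integral of the last term is bounded by $C(\|X\|_{L^2[0,1]}+\|X'\|_{L^2})$. So there is a minimizer with $X'\in L^2$, and $|X|=O(|s|^{1/2})$ at infinity.

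With $\omega=\min_{i\ne\nu}\omega_i$, the equation gives weakly
$$|X|''\ge c\,\omega\min(|X|,1)-|f| .$$
Near each end, $|X|$ is thus convex up to an exponentially small term. Being sublinear, it has a finite limit, and $|s|\,\omega\min(|X|,1)$ is integrable. Since $\omega\asymp s^{-2}$ at $+\infty$ and $\omega\asymp e^{2\theta|s|}$ at $-\infty$, both limits vanish. For every $M$ we then have $|X|''\ge M^2|X|$ near $-\infty$, which gives 1.

Near $+\infty$ the equation reads
$$s^2X''=\mathcal CX+O(|X|^2)+O(e^{-s/2}).$$
The linear part has the solutions $s^{-j}$ and $s^{j+1}$. The eigenspace of $\mathcal C$ in $\mathfrak t$ with $j=1$ is spanned by the $H_\lambda$. Variation of constants therefore gives $X=s^{-1}\sum c_\lambda H_\lambda+O(s^{-7/4})$.

The component of $V$ in $\mathfrak g^\lambda$ satisfies an equation of the same form in the variable $s+c_\lambda$, and it is $O(s^{-7/4})$. A second variation of constants gives 2.

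Finally, the squared distance between two solutions is convex, and strictly so where it is positive. If it is bounded, it vanishes. ∎

We write $h_c=e^U$. At the other end we obtain $h'_c$ and constants $c'_\lambda$.

## 4 Nahm's equations

Here we recall the hyperkähler metric on $\mathcal J$ and then study solutions near a pole. The estimates are uniform on all of $\mathcal J$.

### 4.1 The Nahm metric

For $\Phi=x$ and $h=h(t)\in G_0$, Hitchin's equation is the real Nahm equation
$$(h^{-1}h')'=4[x,x^{*_h}]. \tag{4.1}$$
It splits over the ideals $\mathfrak g^\lambda$. We consider the $\lambda$-component on the interval
$$I_\lambda=(-\ell-c'_\lambda,\ \ell+c_\lambda),\qquad\text{of length }L_\lambda=2\ell+c_\lambda+c'_\lambda .$$
In this section we work in one ideal at a time and drop $\lambda$. Let $r=s+c_\lambda$ be the distance to the right end, and put $h_0=(2r)^H=Q^2$ with $Q=(2r)^{H/2}$.

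The following is due to S. Donaldson in type $A$ [Don84] and to R. Bielawski in general [Bie97]. See also [BFN18, Appendix A] and [BF23, §8].

**Theorem 4.1.** *The moduli space of solutions of Nahm's equations with principal poles at both ends is biholomorphic to $\mathcal J$, and its $L^2$ metric $g_N$ is complete and hyperkähler. The point $(x,p)$ corresponds to a solution $h_N$ of (4.1) with $d(h_N,h_0)\to0$ at the right end and $d(p^*h_Np,h_0')\to0$ at the left end.*

In this description the tangent vector $(\dot x,\gamma)$ is the harmonic form
$$v=\big(\tfrac12\eta',\ \dot x+[x,\eta]\big),\qquad h_N^{-1}(h_N\eta')'=4\big[x^{*_{h_N}},\dot x+[x,\eta]\big]. \tag{4.2}$$
Here $|\eta|_{h_N}\to0$ at the right end and $|\eta-\gamma|_{h_N}\to0$ at the left end. The metric is $g_N(\dot x,\gamma)=\|v\|^2=\int|v|_{h_N}^2dt$.

The Lax matrix $A(\zeta)=x+\frac\zeta2h_N^{-1}h_N'-\zeta^2x^{*_{h_N}}$ satisfies $A'=[A,2\zeta x^{*_{h_N}}]$, so its spectrum does not depend on $t$.

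**Definition 4.2.** We put $\delta=\ell^{-1}+\max_{|\zeta|=1}\big(\text{spectral radius of }\operatorname{ad}A(\zeta)\text{ on }\mathfrak g_0\big)$.

From now on $\delta\le\delta_0$ for a small constant $\delta_0$. In particular $\ell\ge1/\delta$ is large.

**Lemma 4.3.** *On $I$ we have $|x|_{h_N}+|h_N^{-1}h_N'|_{h_N}\le C\big(\delta+\operatorname{dist}(t,\partial I)^{-1}\big)$.*

*Proof.* In a unitary gauge we have skew-Hermitian $T_1,T_2,T_3$ with $T_1'=[T_2,T_3]$ and cyclically. The function $u=\sum|T_i|^2$ satisfies $u''=6\sum_{i<j}|[T_i,T_j]|^2$.

A commuting triple whose Lax matrix is nilpotent for all $|\zeta|=1$ is zero. By compactness and homogeneity,
$$u^2\le C\Big(\sum|[T_i,T_j]|^2+\delta^4\Big),\qquad\text{so}\qquad u''\ge cu^2-C\delta^4 .$$
On an interval $|t-t_0|<\rho$ with closure in $I$, compare $u$ with the supersolution $C\delta^2+C\rho^2(\rho^2-(t-t_0)^2)^{-2}$. ∎

### 4.2 Estimates near a pole

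In this subsection primes on functions denote derivatives in $r$. One elementary lemma covers both the solution and its variations.

**Lemma 4.4.** *Let $\mathcal A$ be a diagonalizable matrix with spectrum in $(-\infty,-1]\cup[2,\infty)$, and split vectors accordingly as $Y=Y_-+Y_+$. Let $Y$ be bounded on $(0,\frac1{2\delta}]$ and satisfy*
$$|rY'-\mathcal AY|\le C(\delta r)^{1/2}|Y| .$$
*For every $\vartheta\in(0,1)$ there is $\varepsilon_1>0$, independent of $\delta$ and $Y$, such that for $0<r\le r_1\le2\varepsilon_1/\delta$*
$$|Y_-(r)|\le\vartheta|Y_+(r)|,\qquad|Y(r)|\le C(r/r_1)^2|Y(r_1)| .$$

*Proof.* Use a norm in which the eigenspaces are orthogonal, and put $\epsilon(r)=C(\delta r)^{1/2}$. Then
$$r|Y_+|'\ge2|Y_+|-\epsilon|Y|,\qquad r|Y_-|'\le-|Y_-|+\epsilon|Y| .$$
If $\epsilon\ll\vartheta$, the cone $|Y_-|>\vartheta|Y_+|$ is preserved as $r$ decreases. Inside it $r|Y_-|'\le-\frac12|Y_-|$, so $Y$ would be unbounded as $r\to0$. This proves the first claim.

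It follows that $r(\log|Y_+|)'\ge2-2\epsilon$. Since $\int\epsilon\,dr/r$ is bounded, the second claim follows. ∎

Write $h_N=Qe^BQ$ and $\xi=r\operatorname{Ad}_Q(x-F)$.

**Proposition 4.5.** *For $r\le2\varepsilon_1/\delta$ we have $|B|+r|B'|+r^2|B''|+|\xi|\le C\delta^2r^2$.*

*Proof.* By the maximum principle in $\zeta$, the spectral radius of $\operatorname{ad}x=\operatorname{ad}A(0)$ is at most $\delta$. So the component of $x-F$ of weight $2j$ is $O(\delta^{j+1})$. This gives $|x-F|\le C\delta^2$, and $|\xi|\le C\delta^2r^2$ for $r\le r_*:=\frac1{2\delta}$.

Since $x-F$ commutes with $E$, we have
$$\mathcal N(h_0)=[x-F,(x-F)^{*_{h_0}}]=O(\delta^4r^2).$$
By (2.2) the function $D=d(h_0,h_N)+C(\delta r)^4$ is convex on $(0,r_*]$, and $D(0+)=0$. Lemma 4.3 gives $D(r_*)\le r_*D'(r_*)\le C$. By convexity, $|B|\le C\delta r$.

Lemma 4.3 and (4.1) also bound $rB'$ and $r^2B''$. By interpolation, $Y=(B,rB',\xi)$ is $O((\delta r)^{1/2})$.

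In terms of $Y$, equation (4.1) is an autonomous system in $\log r$ with a fixed point at $0$. Its linearization $rY'=\mathcal AY$ is
$$r^2B''=\mathcal CB,\qquad r\xi'=(1+\tfrac12\operatorname{ad}H)\xi . \tag{4.3}$$
No $\xi$ appears in the first equation, again because $[E,\xi]=0$. The matrix $\mathcal A$ is diagonalizable with eigenvalues $j+1\ge2$ and $-j\le-1$. As $rY'-\mathcal AY=O(|Y|^2)$, Lemma 4.4 gives $|Y|\le C\delta^2r^2$. The equation then bounds $r^2B''$. ∎

**Proposition 4.6.** *If $\varepsilon_1$ is small enough, the form (4.2) satisfies, for $r\le\varepsilon_1/\delta$,*
$$|\eta|_{h_N}+r|\dot x|_{h_N}+r|v|_{h_N}\le C\delta^{3/2}r^2\|v\| .$$

*Proof.* Put $n=\operatorname{Ad}_Q\eta$, $\dot\xi=r\operatorname{Ad}_Q\dot x$ and $Y=(n,rn',\dot\xi)$. For $(h_0,F)$ in place of $(h_N,x)$, equation (4.2) becomes the system (4.3) for $Y$, because $[E,\dot x]=0$. By Proposition 4.5, the actual equation gives $|rY'-\mathcal AY|\le C\delta^2r^2|Y|$. Since $n$ and $\dot\xi$ are bounded, so is $Y$, and Lemma 4.4 applies.

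Up to signs and an error $O(\delta^2r^2|Y|)$, the two components of $r\operatorname{Ad}_Qv$ are
$$\tfrac12\big(rn'-\tfrac12[H,n]\big),\qquad\dot\xi+\tfrac12[F,n].$$
On the subspace $Y_-=0$ we have $rn'=(j+1)n$ on the summands of spin $j$, where the eigenvalues of $\frac12\operatorname{ad}H$ are at most $j$. So on this subspace the first expression determines $n$, and then the second determines $\dot\xi$. For small $\vartheta$ and $\varepsilon_1$ we conclude that $|Y|\asymp r|v|_{h_N}$.

Now choose $r_1\in[\varepsilon_1/\delta,2\varepsilon_1/\delta]$ with $|v(r_1)|^2\le C\delta\|v\|^2$ and apply Lemma 4.4. ∎

The same estimates hold at the left end after applying $\operatorname{Ad}_p^{-1}$, with $\eta-\gamma$ in place of $\eta$.

## 5 Construction of the harmonic metric

We now glue $h_c$, $h_N$ and $h'_c$ and correct the result to a solution. The cylinder has no positive Green's function, so the correction needs some positivity. It is supplied by the Nahm poles.

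### 5.1 The approximate solution

We fix a large constant $s_1$ and a small constant $\varepsilon\le\varepsilon_1/2$, and take $\delta_0$ small in terms of both. The *neck* is the region $s,s'\ge s_1$. The *windows* are the region $s_1+1\le s\le\varepsilon/\delta$ and its mirror image.

By Lemma 4.3 we may assume that $\operatorname{ad}(h_N^{-1}h_N')$ has norm at most $\frac12$ on the neck. For every constant $Y\in\mathfrak g$ we then have
$$\big|\partial_t|Y|_{h_N}\big|\le\tfrac14|Y|_{h_N}. \tag{5.1}$$
As $h_N$ is bounded at $s=s_1$ and $p^*h_Np$ is bounded at $s'=s_1$, on the neck
$$|zP|_{h_N}\le Ce^{-3s/4},\qquad|z'\operatorname{Ad}_pP'|_{h_N}\le Ce^{-3s'/4}. \tag{5.2}$$
For $t\ge0$ we have $s'\ge1/\delta$, so the second term is smaller than every power of $\delta$.

Let $W(t)$ equal $s^{-2}$ on the right window, $s'^{-2}$ on the left window, and $0$ elsewhere. Put
$$\rho(t)=e^{-\theta_0|s|}+e^{-\theta_0|s'|},\qquad \theta_0=\min(\theta,\tfrac14).$$

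**Proposition 5.1.** *There is an adapted metric $h_{\rm app}$ with*
$$|\mathcal N(h_{\rm app})|\le C\delta^2(W+\rho).$$
*For $s,s'\ge s_1+1$ it is independent of $y$, takes values in $G_0$, and satisfies $d(h_{\rm app},h_N)\le CW$.*

*Proof.* We describe $h_{\rm app}$ for $t\ge0$. The other half is treated in the frame given by $p$.

*The region $s\le s_1$.* Here $\Phi=\Phi_++\pi$, where $\pi$ lies in a fixed finite-dimensional space of terms of degree $\le-1$. By (5.2) and $|x-F|\le C\delta^2$, its coefficients in the variable $z$ are $O(\delta^2)$.

The operator $\operatorname{ad}\Phi_+$ on $L\mathfrak g$ is normal for the $L^2$ product defined by $h_\infty$ on $|z|=1$. So the degree $-1$ part of $\pi$ can be written as $q+[\Phi_+,Y]$, with $\deg Y=-2$ and $[\Phi_+,q]=0$. For $k=e^Y$ we obtain, in the norm of $h_\infty$,
$$\operatorname{Ad}_k\Phi=\Phi_++q+O(\delta^2e^{2\theta s}),\qquad|\Phi_+|\le Ce^{-\theta s},\qquad|q|\le C\delta^2e^{\theta s}.$$
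By normality $q$ also commutes with $\Phi_+^{*_{h_\infty}}$. We set $h_{\rm app}=k^*h_ck$. Proposition 3.1(1) gives $|\mathcal N(h_{\rm app})|\le C\delta^2e^{\theta s}$.

*The region $s\ge s_1+1$.* Let now $Q=\prod_\lambda(2(s+c_\lambda))^{H_\lambda/2}$, so that $h_N=Qe^BQ$ and $h_c=Qe^VQ$. Let $\chi$ be a fixed cutoff function of $\delta s$, equal to $1$ for $s\le\varepsilon/(2\delta)$ and to $0$ for $s\ge\varepsilon/\delta$. Set
$$h_{\rm app}=Qe^{B+\chi V}Q .$$

For a metric $Qe^{X(s)}Q$, the quantity $s^2\operatorname{Ad}_Q\mathcal N$ is a smooth function $\mathcal F$ of the data
$$\big(X,\ sX',\ s^2X'',\ s\operatorname{Ad}_Q(\Phi-F)\big)$$
and of the bounded ratios $s/(s+c_\lambda)$. It vanishes at $0$, at the data $D_1$ of $(h_N,x)$ and at the data $D_2$ of $(h_c,\Phi_+)$.

On the window $|D_1|\le C\delta^2s^2$ and $|D_2|\le Cs^{-2}$, by Propositions 4.5 and 3.1. Hence
$$|\mathcal F(D_1+D_2)|\le C|D_1||D_2|\le C\delta^2 .$$
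The cutoff changes the data only where $s^{-2}\le C\delta^2$, and the term $z'\operatorname{Ad}_pP'$ is negligible. So $|\mathcal N(h_{\rm app})|\le C\delta^2s^{-2}$ on the window.

For $s\ge\varepsilon/\delta$ we have $h_{\rm app}=h_N$, and (5.2) gives $|\mathcal N(h_{\rm app})|\le Ce^{-3s/4}\le C\delta^2e^{-s/4}$.

*The region $s_1\le s\le s_1+1$.* Both metrics have the form $h_c^{1/2}e^Xh_c^{1/2}$ with $X=O(\delta^2)$ in $C^2$. We interpolate between the two $X$ with a cutoff function. Since $\Phi-\Phi_+=O(\delta^2)$ here, the error is $O(\delta^2)$. ∎

**Lemma 5.2.** *If $s_1$ is large and $\varepsilon$ is small, then every equivariant $h_{\rm app}$-Hermitian $B$ satisfies, on each circle $t=\mathrm{const}$,*
$$\int\big(|\nabla_yB|^2+|[\Phi,B]|^2\big)dy\ge cW(t)\int|B|^2dy .$$

*Proof.* Consider the right window. There $\nabla_y=\partial_y+O(1/s)$, with a coefficient that is independent of $y$. So the first term controls the difference between $B$ and its mean value $B^0$. By equivariance $B^0\in\mathfrak g_0$.

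In a unitary frame, $2s\Phi$ is as close to $F$ as we wish. A Hermitian element of $\mathfrak g_0$ that commutes with $F$ also commutes with $E$, and so it vanishes. Hence $|[\Phi,B^0]|\ge c|B^0|/s$. Together with $|\Phi|\le C/s$ this proves the claim. ∎

### 5.2 Correction to a true solution

**Theorem 5.3.** *If $\delta_0$ is small enough, there is an adapted harmonic metric $h$ with $\sup d(h_{\rm app},h)\le C\delta^2$.*

*Proof.* On the cylinder $|t|\le T$ there is a unique harmonic metric $h_T$ with boundary value $h_{\rm app}$, see [Don92] and [LM20, §2]. It takes values in $G$, since the heat flow that produces it preserves $G$. It is equivariant by uniqueness. Let $\mu(T)=\sup d(h_{\rm app},h_T)$.

By (2.2) we have $d(h_{\rm app},h_T)\le C(T^2-t^2)$. For $T<T'$ the function $d(h_T,h_{T'})$ is subharmonic, hence at most $C(T'^2-T^2)$. So $\mu$ is continuous and $\mu(0+)=0$. We show that $\mu\le1$ implies $\mu\le C\delta^2$, with $C$ independent of $T$.

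Assume $\mu\le1$. Put $\psi=\operatorname{tr}(h_{\rm app}^{-1}h_T)-\dim\mathfrak g$, which is comparable to $d(h_{\rm app},h_T)^2$. Let $\bar\psi(t)$ be its mean over $y$. By (2.3), Proposition 5.1 and Lemma 5.2,
$$\bar\psi''-cW\bar\psi\ge-C\mu\delta^2(W+\rho),\qquad\bar\psi(\pm T)=0 .$$

To build a barrier, choose $\phi\ge0$ with support in $(s_1+1,s_1+2)$ and with the same integral as $e^{-\theta_0|s|}$. Then $\beta_0''=\phi-e^{-\theta_0|s|}$ has a bounded solution on $\mathbb R$. For a large constant $A$, the function $\beta=A+\beta_0(s)+\beta_0(s')$ is positive and satisfies
$$\beta''-cW\beta\le-(W+\rho).$$
The maximum principle gives $\bar\psi\le C\mu\delta^2\beta\le C\mu\delta^2$.

Extended by zero, $\psi$ satisfies $\Delta\psi\ge-C\mu\delta^2$ weakly. The mean value inequality on unit discs gives $\psi\le C\mu\delta^2$ everywhere. Thus $\mu^2\le C\mu\delta^2$, as claimed.

If $C\delta_0^2<1$, continuity gives $\mu(T)\le C\delta^2$ for all $T$. Uniformly bounded harmonic metrics have a locally smoothly convergent subsequence [LM20, §2]. Its limit as $T\to\infty$ is $h$. ∎

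Together with Lemma 2.3 this proves Theorem 1.1.

## 6 The hyperkähler metric at small radius

In this last section we prove Theorem 1.2 by an upper and a lower bound, and then pass to the limit.

### 6.1 The upper bound

**Proposition 6.1.** *If $\delta\le\delta_0$, then $g_R\le(1+C\delta^2)g_N$.*

*Proof.* Let $v$ and $\eta$ be as in (4.2), with $\|v\|=1$. Proposition 4.6 gives $|v|\le C\delta^{3/2}s$ for $s_1\le s\le\varepsilon/\delta$. Using the Cauchy–Schwarz inequality on the rest of the neck, we find
$$\int_{\rm neck}e^{-s/4}|v|_{h_N}\,dt\le C\delta^{3/2}. \tag{6.1}$$
By (5.1) we have $\partial_s|\eta|\le\frac14|\eta|+2|v|$, and $|\eta|\le C\delta^{3/2}$ at $s=s_1$. Together with the mirror argument, this gives on the neck
$$|\eta|_{h_N}\le C\delta^{3/2}e^{s/4},\qquad|\eta-\gamma|_{h_N}\le C\delta^{3/2}e^{s'/4}. \tag{6.2}$$

Let $\chi_1(s)$ vanish for $s\le s_1$ and equal $1$ for $s\ge s_1+1$. Put
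$$\tilde\eta=\chi_1(s)\,\eta\quad(t\ge0),\qquad \tilde\eta=\gamma+\chi_1(s')(\eta-\gamma)\quad(t\le0),$$
and let $\tilde v=v_{\tilde\eta}$ be the form (2.4).

We first consider the ends. The variation $\dot\Phi$ consists of terms of degree $\le-1$. Their coefficients in the variable $z$ are $O(\delta^{3/2})$, as one sees by evaluating Proposition 4.6, (5.2) and (6.2) at $s=s_1$. Hence $|\tilde v|_{h_{\rm app}}\le C\delta^{3/2}e^{\theta s}$ for $s\le s_1+1$. This region and its mirror image contribute $O(\delta^3)$ to $\|\tilde v\|^2$.

In the remaining region
$$\tilde v-v=\big(0,\ z[P,\eta]+z'[\operatorname{Ad}_pP',\eta-\gamma]\big).$$
By (5.2) and (6.2) its norm is at most $C\delta^{3/2}(e^{-s/2}+e^{-s'/2})$. With (6.1) it follows that this region contributes at most $1+C\delta^3$ when measured with $h_N$.

Replacing $h_N$ by $h_{\rm app}$ changes the integrand by at most $CW|\tilde v|^2\le C\delta^3$. This happens only on the windows, which have length at most $\varepsilon/\delta$. Thus $\|\tilde v\|_{h_{\rm app}}^2\le1+C\delta^2$. By Theorem 5.3 the same holds for $h$, and (2.5) finishes the proof. ∎

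### 6.2 The lower bound

For forms $v_i=(v_i^{0,1},v_i^{1,0})$ put
$$\Omega(v_1,v_2)=\frac1{2\pi}\int\big(\kappa(v_1^{0,1},v_2^{1,0})-\kappa(v_2^{0,1},v_1^{1,0})\big)dt\,dy .$$
For every metric $h$ we have $|\Omega(v_1,v_2)|\le\|v_1\|_h\|v_2\|_h$. On Nahm forms the same expression is the holomorphic symplectic form $\Omega_N$ of $g_N$. The second complex structure acts on harmonic forms by $Jv=\big({-(v^{1,0})^{*}},(v^{0,1})^{*}\big)$, with adjoints taken for $h_N$, and $\Omega_N(v,Jv)=\|v\|^2$.

**Lemma 6.2.** *On the forms (2.4), $\Omega$ does not depend on the choice of $\eta$ and equals $\Omega_N$.*

*Proof.* Two choices of $\eta$ differ by a compactly supported section. Independence follows by integration by parts from $\bar\partial v^{1,0}+[v^{0,1},\Phi]=0$.

Now take $\eta=\chi(t)\gamma$, where $\chi$ passes from $1$ to $0$ inside the neck. Then $v^{0,1}$ is independent of $y$, so the terms of $v^{1,0}$ that contain $z$ or $z'$ integrate to zero. What remains is $\Omega_N$, evaluated on representatives of the same tangent vectors. ∎

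*Proof of Theorem 1.2.* The upper bound is Proposition 6.1. Let $X$ be a tangent vector with $g_N(X)=1$, and let $X'=JX$. By Lemma 6.2, (2.5) and Proposition 6.1,
$$1=|\Omega_N(X,X')|^2\le g_R(X)\,g_R(X')\le(1+C\delta^2)\,g_R(X).\qquad∎$$

### 6.3 The three-dimensional limit

Define $\varsigma_R:\mathcal J\to\mathcal J$, on the factor belonging to $\mathfrak g^\lambda$, by
$$\varsigma_R(x,p)=\big(L_\lambda^{-1}\operatorname{Ad}(L_\lambda^{-H_\lambda/2})x,\ L_\lambda^{-H_\lambda/2}\,p\,L_\lambda^{H_\lambda/2}\big).$$
This map is induced by stretching a Nahm solution from the unit interval to $I_\lambda$. It divides both the spectrum of the Lax matrix and the $L^2$ metric by $L_\lambda$.

*Proof of Theorem 1.3.* On the image under $\varsigma_R$ of a compact set we have $\delta=O(1/\ell)$. Since $L_\lambda=2\ell+O(1)$, Theorem 1.2 gives both convergence statements. As $g_1$ is complete, Lemma 2.2 shows that $(\mathcal J,g_1)$ is a pointed limit of the spaces $(\mathcal M_R,2\ell\,g_R)$.

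For $A_{N-1}^{(1)}$ we have $G_0=PGL_N$. By [Don84] and H. Nakajima's theorem that the Nahm transform is an isometry [Nak93], $(\mathcal J,g_1)$ is, up to scale, the moduli space of centred monopoles of charge $N$.

It remains to compute $L$ for $N=2$. Take $P=P'=E$. Then $\ell=2\log(1/R)$, and in the standard representation $-\det\Phi=R^2(w+u+w^{-1})$ for a constant $u$. Write $U=\frac12(\psi+s)H$ and $\varrho=8e^{-s/2}$. Equation (3.1) becomes
$$\psi_{\varrho\varrho}+\varrho^{-1}\psi_\varrho=\sinh\psi .$$

B. McCoy, C. Tracy and T. T. Wu [MTW77] constructed a solution on $(0,\infty)$ that tends to $0$ at infinity and satisfies
$$e^{\psi/2}=-\tfrac\varrho2\big(\log\tfrac\varrho8+\gamma_E+o(1)\big)\qquad(\varrho\to0).$$
For this solution $U=\log\big(2(s-2\gamma_E)+o(1)\big)H$ as $s\to\infty$. By the uniqueness in Proposition 3.1 it is our solution, so $c_\lambda=c'_\lambda=-2\gamma_E$. Hence $L=4\log(1/R)-4\gamma_E$. ∎

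**Remark 6.3.** Theorem 1.2 describes the part of $\mathcal M_R$ on which the Higgs field is small in the neck and the holonomy is close to the vertex of the alcove given by $\nu$. It allows monopole configurations whose size, in the rescaled metric, grows like a small multiple of $\log(1/R)$. We have not described the rest of $\mathcal M_R$. We expect the remaining limits over bounded subsets of the Hitchin base to be Nahm spaces of Levi subgroups, but a proof would need end solutions that are not rotationally symmetric.

## References

[BB04] O. Biquard, P. Boalch. Wild non-abelian Hodge theory on curves. *Compos. Math.* 140 (2004).

[BF23] R. Bielawski, L. Foscolo. Hypertoric varieties, $W$-Hilbert schemes, and Coulomb branches. arXiv:2304.08125.

[BFN18] A. Braverman, M. Finkelberg, H. Nakajima. Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II. *Adv. Theor. Math. Phys.* 22 (2018).

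[Bie97] R. Bielawski. Hyperkähler structures and group actions. *J. London Math. Soc.* 55 (1997).

[Cao26] S. Cao. The Nahm transform for charge-two periodic monopoles and ALG\* gravitational instantons. arXiv:2612.32752.

[CDP10] H.-Y. Chen, N. Dorey, K. Petunin. Wall crossing and instantons in compactified gauge theory. arXiv:1004.0703.

[CH97] G. Chalmers, A. Hanany. Three dimensional gauge theories and monopoles. *Nucl. Phys. B* 489 (1997).

[CK02] S. Cherkis, A. Kapustin. Hyperkähler metrics from periodic monopoles. *Phys. Rev. D* 65 (2002).

[CV92] S. Cecotti, C. Vafa. Exact results for supersymmetric $\sigma$ models. *Phys. Rev. Lett.* 68 (1992).

[DN19] D. Dumas, A. Neitzke. Asymptotics of Hitchin's metric on the Hitchin section. *Comm. Math. Phys.* 367 (2019).

[Don84] S. K. Donaldson. Nahm's equations and the classification of monopoles. *Comm. Math. Phys.* 96 (1984).

[Don92] S. K. Donaldson. Boundary value problems for Yang–Mills fields. *J. Geom. Phys.* 8 (1992).

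[FMSW22] L. Fredrickson, R. Mazzeo, J. Swoboda, H. Weiß. Asymptotic geometry of the moduli space of parabolic $SL(2,\mathbb C)$-Higgs bundles. *J. London Math. Soc.* 106 (2022).

[Fos17] L. Foscolo. A gluing construction for periodic monopoles. *Int. Math. Res. Not.* (2017).

[Fre20] L. Fredrickson. Exponential decay for the asymptotic geometry of the Hitchin metric. *Comm. Math. Phys.* 375 (2020).

[FY26] L. Fredrickson, A. Yae. Hyperkähler degenerations from parabolic $SL(2,\mathbb C)$-Higgs bundles moduli spaces on the punctured sphere to hyperpolygon spaces. arXiv:2601.10656.

[GIL15] M. Guest, A. Its, C.-S. Lin. Isomonodromy aspects of the $tt^*$ equations of Cecotti and Vafa I. Stokes data. *Int. Math. Res. Not.* (2015).

[GMN10] D. Gaiotto, G. Moore, A. Neitzke. Four-dimensional wall-crossing via three-dimensional field theory. *Comm. Math. Phys.* 299 (2010).

[GMN13] D. Gaiotto, G. Moore, A. Neitzke. Wall-crossing, Hitchin systems, and the WKB approximation. *Adv. Math.* 234 (2013).

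[HHM25] L. Heller, S. Heller, C. Meneses. Semiclassical limits of strongly parabolic Higgs bundles and hyperpolygon spaces. arXiv:2512.24236.

[HHM26] L. Heller, S. Heller, C. Meneses. Universal expansions of Hitchin metrics on punctured spheres. arXiv:2612.35073.

[Hol21] M. Holdt. Hyperkähler metrics on the moduli space of weakly parabolic Higgs bundles. arXiv:2106.16017.

[JY26] X. Jin, Z. Yun. Mirror symmetry of the affine Toda systems. arXiv:2605.21159.

[Kac90] V. Kac. *Infinite dimensional Lie algebras.* 3rd ed., Cambridge University Press, 1990.

[Kos78] B. Kostant. On Whittaker vectors and representation theory. *Invent. Math.* 48 (1978).

[LM20] Q. Li, T. Mochizuki. Complete solutions of Toda equations and cyclic Higgs bundles over non-compact surfaces. arXiv:2010.05401.

[Moc23] T. Mochizuki. Asymptotic behaviour of the Hitchin metric on the moduli space of Higgs bundles. arXiv:2305.17638.

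[MSWW19] R. Mazzeo, J. Swoboda, H. Weiß, F. Witt. Asymptotic geometry of the Hitchin metric. *Comm. Math. Phys.* 367 (2019).

[MTW77] B. McCoy, C. Tracy, T. T. Wu. Painlevé functions of the third kind. *J. Math. Phys.* 18 (1977).

[MW96] E. Martinec, N. Warner. Integrable systems and supersymmetric gauge theory. *Nucl. Phys. B* 459 (1996).

[Nak93] H. Nakajima. Monopoles and Nahm's equations. In: *Einstein metrics and Yang–Mills connections*, Dekker, 1993.

[Sim88] C. Simpson. Constructing variations of Hodge structure using Yang–Mills theory and applications to uniformization. *J. Amer. Math. Soc.* 1 (1988).

[SW96] N. Seiberg, E. Witten. Gauge dynamics and compactification to three dimensions. arXiv:hep-th/9607163.
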